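\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={450pt,675pt}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\fa{\mathfrak a}
\newcommand\cP{\mathcal P}
\newcommand\cL{\mathcal L}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\erg{/\!\!/}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\Cov{Cov}

\begin{document}
\title[Bottom of the spectrum and arithmetic normal subgroups]
{Bottom of the $L^2$ spectrum\\ and arithmetic normal subgroups}
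\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a small bottom of the spectrum on a quotient of
$\SL(n,\R)/\mathrm{SO}(n)$ always has an arithmetic origin. Every discrete
torsion-free subgroup of $\SL(n,\R)$ has a normal subgroup which is trivial or a
lattice in a Lie subgroup of higher rank, and which has the same bottom of the
spectrum up to an error of $n/4$, on a scale from $0$ to $(n^3-n)/12$. In the
trivial case, the upper bound for the growth given by property~(T) is
asymptotically halved.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=\SL(n,\R)$ with $n\ge3$, let $K=\mathrm{SO}(n)$ and let $X=G/K$. We write
$\fa$ for the space of diagonal matrices of trace zero, $A=\exp\fa$, and
$\overline{\fa^+}$ for the chamber $H_1\ge\dots\ge H_n$. The metric of $X$ is
normalized by $\la H,H'\ra=\tr(HH')$. The half sum of positive roots
$\rho=\frac12\sum_{i<j}(e_i-e_j)$ then satisfies $\|\rho\|^2=(n^3-n)/12$. We denote
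by $g^+\in\overline{\fa^+}$ the Cartan projection of $g\in G$, and we put
$H^+=(\exp H)^+$. Let $\Gamma$ be a discrete torsion-free subgroup of $G$, let
$Y=\Gamma\backslash X$, and let $\lambda_0(Y)\in[0,\|\rho\|^2]$ be the bottom of
the $L^2$ spectrum of $-\Delta_Y$.

Consider the exponent
\[
\kappa=\kappa(\Gamma)=\inf\Bigl\{s>0\Bigm|\sum\nolimits_{\gamma\in\Gamma}
e^{-\la\rho,\gamma^+\ra-s\|\gamma^+\|}<+\infty\Bigr\}.
\]
Anker and Zhang \cite{AZ} extended as follows the rank one formula of Elstrodt,
Patterson, Sullivan and Corlette. In their notation,
$\kappa=\max\{0,\delta''(\Gamma)-\|\rho\|\}$.

\begin{theorem}\label{AZ}
We have $\lambda_0(Y)=\|\rho\|^2-\kappa(\Gamma)^2$.
\end{theorem}

The exponent $\kappa$ was then related to Quint's growth indicator $\psi_\Gamma$
\cite{Q1}, to the joint spectrum and to temperedness in \cite{WZ,LWW,W}. These
results leave open which groups have a small $\lambda_0$. Lattices in large
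subgroups of $G$ provide examples, see \cite{BK}. In the other direction,
property~(T) keeps $\lambda_0(Y)$ away from $0$ unless $\Gamma$ is a lattice
\cite{Leu,Q2}. More precisely, in infinite covolume \cite[Theorem~7.1]{LO},
\begin{equation}\label{T}
\psi_\Gamma\le\la2\rho-\Theta,\cdot\,\ra,\qquad\text{where}\quad
\Theta=\tfrac12\sum\nolimits_{i\le n/2}(e_i-e_{n+1-i}).
\end{equation}
Fr\k{a}czyk and Oh \cite{FO} asked whether \eqref{T} can be improved for Zariski
dense groups. For such groups, it is known that $\lambda_0(Y)$ is an $L^2$
eigenvalue only if $\Gamma$ is a lattice \cite{EFLO,FL}.

In this paper we prove that lattices in subgroups account for $\lambda_0(Y)$, up
to an error term coming from rank one. We assume neither Zariski density, nor
finite generation, nor the existence of an $L^2$ eigenfunction.

\begin{theorem}\label{main}
There exist integers $k_1,\dots,k_r\ge3$, with $r\ge0$ and $k=\sum k_j\le n$, and a
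closed connected subgroup $L$ of $G$, normalized by $\Gamma$, with the following
properties.
\begin{enumerate}
\item[\rm(i)] The normal subgroup $\Gamma_L=\Gamma\cap L$ of $\Gamma$ is a lattice in $L$.
\item[\rm(ii)] If $r\ge1$, then $L$ contains conjugates of the block diagonal group
$\prod_j\SL(k_j,\R)$, and the group they generate acts ergodically on $L/\Gamma_L$.
\item[\rm(iii)] If $r=0$, then $L=\{e\}$ and $\psi_\Gamma\le\la\rho+\Theta,\cdot\,\ra$.
\item[\rm(iv)] With $\lambda_*=\|\rho\|^2-\sum_j(k_j^3-k_j)/12$, we have
\[
\lambda_*-\tfrac12\bigl\lfloor\tfrac{n-k}2\bigr\rfloor
\le\lambda_0(Y)\le\lambda_0(\Gamma_L\backslash X)\le\lambda_*.
\]
\end{enumerate}
\end{theorem}

In particular, the abstract group $\Gamma$ alone may force $\lambda_0(Y)$ to be
nearly maximal.

\begin{corollary}\label{cor}
Assume that {\rm(a)} $\Gamma$ does not contain $\Z^2$, or {\rm(b)} $\Gamma$ has the
Haagerup property, or {\rm(c)} $\Gamma$ is Zariski dense and is not a lattice. Then
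\[
\lambda_0(Y)\ge\|\rho\|^2-\tfrac12\lfloor\tfrac n2\rfloor
\qquad\text{and}\qquad\psi_\Gamma\le\la\rho+\Theta,\cdot\,\ra.
\]
\end{corollary}

This applies to every discrete embedding of a torsion-free hyperbolic group or of
a right-angled Artin group. It improves \eqref{T} for all $n\ge4$. Notice that
$\|\Theta\|^2\le n/4$, whereas $\|\rho\|^2\sim n^3/12$.

\begin{remark}\label{arith}
By theorems of Auslander and Wang, $\Gamma_L$ projects to a lattice in the quotient
of $L$ by its amenable radical. By (ii), each irreducible factor of this lattice has
rank at least $2$, hence is arithmetic by Margulis' theorem.
\end{remark}

\begin{remark}
The error term is needed. Let $\Gamma$ be the group of integer matrices, congruent
to the identity modulo $3$, which are block upper triangular with
$\lfloor n/2\rfloor$ diagonal blocks of size $2$. Then $L=\{e\}$, and separation of
variables gives $\lambda_0(Y)=\|\rho\|^2-\frac12\lfloor\frac n2\rfloor$. We do not
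determine the best constant in case (c) of Corollary~\ref{cor}, and we do not treat
other semisimple groups.
\end{remark}

The proof has three steps. First, the high entropy method of Einsiedler and Katok
\cite{EK} produces an invariant mean on $G/\Gamma$. This method was applied in
infinite covolume by Fr\k{a}czyk and Lee \cite{FL}, who start from a finite
invariant measure. Here the mass may escape, so we work on a compactification.
Second, we recover finite invariant measures on $G/\Gamma$ itself, by means of the
heat flow on unipotent orbits. Third, Ratner's theorems produce $L$.

We use left actions, and we set $\Omega=G/\Gamma$, so that
$Y\simeq K\backslash\Omega$. Given a nonsingular action of a group $V$ on a standard
measure space $W$, we write $W\erg V$ for the space of ergodic components. A
\emph{density} is a nonnegative $L^1$ function of integral $1$, and groups act on
$L^1$ by push-forward. By taking square roots, one sees that a group with
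property~(T) which has almost invariant densities has an invariant density. We
refer to \cite{BHV,Zim} for the standard facts about property~(T), induced actions,
and the theorems of Mautner and Moore.

\section{First step: an invariant mean}

For $I\subset\{1,\dots,n\}$, let $\rho_I=\frac12\sum_{i,j\in I,\,i<j}(e_i-e_j)$. For
$i\ne j$, let $U_{ij}$ be the root group of $e_i-e_j$. To an ordered partition of
$\{1,\dots,n\}$ we attach three groups: the product $M$ of the $\SL(\R^I)$ over the
parts $I$ with $|I|\ge3$, the group $U^-$ generated by the $U_{ij}$ such that the
part of $i$ strictly precedes that of $j$, and the transpose $U$ of $U^-$.

\begin{proposition}\label{step1}
There exist an ordered partition of $\{1,\dots,n\}$ and numbers $t_I\in[0,1]$, with
$t_I=1$ if $|I|\ge3$, such that $\mu=\sum_It_I\rho_I$ satisfies
\[
\mu\in\overline{\fa^+},\qquad\|\mu\|=\kappa,\qquad\psi_\Gamma\le\la\rho+\mu,\cdot\,\ra,
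\]
and such that $\Omega\erg U$ carries an $M$-invariant density.
\end{proposition}

We begin with the definition of $\mu$. Set $G_R=\{g\in G\mid\|g^+\|\le R\}$.

\begin{lemma}\label{eigen}
There exist $\mu\in\overline{\fa^+}$ with $\|\mu\|=\kappa$ and a positive
$K$-invariant function $\varphi$ on $\Omega$, with $\log\varphi$ Lipschitz on $Y$,
such that
\begin{equation}\label{mean}
\int_K\varphi(gkx)\,dk=\Xi(g)\,\varphi(x),\qquad
\Xi(g)\le e^{\la\mu-\rho,g^+\ra+o(\|g^+\|)}.
\end{equation}
Moreover $\psi_\Gamma\le\la\rho+\mu,\cdot\,\ra$. If $\kappa>0$, set $v=\mu/\kappa$ and
$a=\exp v$. Then, for a sequence of integers $T\to+\infty$, there are Borel sets
$E_T\subset\Omega$ such that
\begin{equation}\label{ET}
|E_T|\ge e^{(\kappa-\la\rho,v\ra)T-o(T)},\qquad E_T\cup a^TE_T\subset G_{o(T)}\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
The positive solutions of $-\Delta_Y\varphi=\lambda_0(Y)\varphi$, normalized at a
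point, form a nonempty compact convex set \cite{Sul}. Their logarithms are Lipschitz
by the Cheng--Yau estimate. Take an extreme point $\varphi$. The left hand side of
\eqref{mean} is a solution bounded by a multiple of $\varphi$, hence is proportional
to $\varphi$. The factor $\Xi$ is a positive spherical function with eigenvalue
$\lambda_0(Y)$. By Karpelevich's theorem (see \cite{GJT}), it has a real parameter
$\mu\in\overline{\fa^+}$, and $\|\mu\|=\kappa$ by Theorem~\ref{AZ}. The bound on $\Xi$
is Harish-Chandra's.

Let $\Omega_0=G_2\Gamma\subset\Omega$. For $H\in\overline{\fa^+}$, let $n(H)$ count the
$\gamma\in\Gamma$ with $\|\gamma^+-H\|\le1$. If $\gamma=k\,e^{\gamma^+}k'$ is one of
them, every $g\in(G_1\cap e^{-H}G_1e^H)k'$ satisfies $g\in G_1$ and
$e^Hg\gamma^{-1}\in G_2$. These $g$ have Haar measure $\gtrsim e^{-2\la\rho,H\ra}$, and
the map $(g,\gamma)\mapsto g\Gamma$ is at most $|\Gamma\cap G_4|^2$ to one. Hence
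\[
n(H)\,e^{-2\la\rho,H\ra}\lesssim|\Omega_0\cap e^{-H}\Omega_0|
\lesssim\int_{\Omega_0}\varphi(e^Hx)\,dx\lesssim\Xi(e^H).
\]
Thus $n(H)\le e^{\la\rho+\mu,H\ra+o(\|H\|)}$, which bounds $\psi_\Gamma$. If $\kappa>0$,
its definition provides a sequence $H\to\infty$ with
$n(H)\ge e^{\la\rho,H\ra+\kappa\|H\|-o(\|H\|)}$. The two bounds force $H/\|H\|\to v$.
Take $T=\lfloor\|H\|\rfloor$ and $E_T=\Omega_0\cap e^{-H}\Omega_0$.
\end{proof}

If $\kappa=0$, Proposition~\ref{step1} holds with the partition into singletons. We
assume $\kappa>0$ in the rest of this section.

Let $\mathcal A$ be the algebra of bounded functions $F$ on $\Omega$ such that
$\|F(g\,\cdot)-F\|_\infty\to0$ as $g\to e$. Let $\mathcal B$ be a separable
$G$-invariant unital $C^*$-subalgebra of $\mathcal A$ containing the functions
$x\mapsto\varphi(gx)/\varphi(x)$, and let $\widehat\Omega$ be its spectrum. Fix a
torsion-free cocompact lattice $\Lambda$ of $G$. Then
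$Z=\widehat\Omega\times G/\Lambda$ is a compact metrizable $G$-space, on which $G$ acts
locally freely and unipotent subgroups act freely. The ratio
$\varphi(gx)/\varphi(x)$ extends to a continuous positive cocycle $\sigma(g,z)$ on
$Z$, and $\int_K\sigma(gk,z)\,dk=\Xi(g)$.

For $H\in\fa$, let $N_H$ be the group generated by the $U_{ij}$ with $H_i>H_j$. Let
$m$ be an $A$-invariant probability measure on $Z$, let $N$ be $N_H$ or one of its
root groups, and let $m_z$ denote the leafwise measures of $m$ on $N$. The entropy
contribution of $N$ is
\[
D(H,N)=\int_Z\log\frac{m_z(B)}{m_z(e^{-H}Be^H)}\,dm(z),
\]
where $B$ is any bounded neighborhood of $e$ in $N$ with $e^{-H}Be^H\subset B$. Write
$D(H)=D(H,N_H)$. Leafwise measures are unchanged on passing to $A$-ergodic
components, and they are Haar measures if and only if $m$ is $N$-invariant
\cite{EK,EL}. We shall use the following results of Einsiedler and Katok
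\cite[Theorems 8.4 and 8.5]{EK}, which do not require $Z$ to be homogeneous (see also
\cite[Section 4]{BRW}).
\begin{enumerate}
\item[(EK1)] $m_z$ is the product of the leafwise measures on the root groups. Hence
$D(H)=\sum_{H_i>H_j}d_{ij}(H_i-H_j)$, where $d_{ij}\in[0,1]$ is defined by
$D(H,U_{ij})=d_{ij}(H_i-H_j)$.
\item[(EK2)] If $m$ is ergodic, $i,j,l$ are distinct and $d_{ij},d_{jl}>0$, then $m$ is
$U_{il}$-invariant. In particular $d_{il}=1$.
\end{enumerate}
Set $c_{ij}=d_{ij}+d_{ji}-1$ and
\[
\mathcal F(H)=D(H)+D(-H)-2\la\rho,H^+\ra=\sum\nolimits_{i<j}c_{ij}\,|H_i-H_j|.
\]

\begin{lemma}\label{upper}
For every $A$-invariant $m$ and every $H\in\fa$, we have $\mathcal F(H)\le2\kappa\|H\|$.
\end{lemma}

\begin{proof}
Let $b=e^H$, $N=N_H$, $B_k=b^{-k}Bb^k$ and $\chi(H)=\int\log\sigma(b,z)\,dm(z)$. As
$\chi$ is linear, it suffices to prove that $D(H)+\chi(H)\le\la\rho+\mu,H^+\ra$. By
Birkhoff's theorem, $\frac1k\log(\sigma(b^k,z)/m_z(B_k))$ converges almost everywhere
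to a function of integral $D(H)+\chi(H)$. Let $t<D(H)+\chi(H)$. Then there are $z$
and a set $E\subset B$ with $m_z(E)>0$ such that, for all large $k$,
\[
\sigma(b^k,uz)\ge e^{tk}\,m_z(B_ku)\qquad\forall\,u\in E.
\]
Choose a neighborhood $B'$ of $e$ with $B'^{-1}B'\subset B$, and a maximal family of
points $u_i\in E$ such that the sets $B'_ku_i$ are disjoint. The sets $B_ku_i$ cover
$E$. For $u\in B'_ku_i$, the cocycle identity gives
$\sigma(b^ku,z)\asymp\sigma(b^k,u_iz)$. Hence
\[
\int_{B^2}\sigma(b^ku,z)\,du\gtrsim e^{tk}\,|B'_k|\asymp e^{(t-2\la\rho,H^+\ra)k}.
\]
On the other hand, $\sigma(b^kpu,z)\asymp\sigma(b^ku,z)$ for $p$ in a bounded subset of
the parabolic subgroup opposite to $N$, because $b^kpb^{-k}$ stays bounded. So, for
some $R$, the same integral is
\[
\lesssim\int_{G_R}\sigma(b^kg,z)\,dg=\Xi(b^k)\int_{G_R}\sigma(g,z)\,dg.
\]
By \eqref{mean}, $t\le\la\rho+\mu,H^+\ra$.
\end{proof}

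The next proof follows Misiurewicz's proof of the variational principle. We also
average over an amenable subgroup of the centralizer of $a$, as in \cite{BFH}.

\begin{lemma}\label{lower}
There is an $A$-invariant ergodic probability measure on $Z$ such that
$\mathcal F(v)=2\kappa$, and $d_{ij}=1$ whenever $i<j$ and $\mu_i=\mu_j$.
\end{lemma}

\begin{proof}
Let $P$ be the solvable group generated by $A$ and the $U_{ij}$ with $i<j$ and
$\mu_i=\mu_j$. It centralizes $a$. Choose F\o lner sets $P_T\subset P\cap G_{o(T)}$. Let
$\nu_T$ be the normalized Haar measure on $E_T\times G/\Lambda$, pushed to $Z$, and let
$m_T$ be the average of $a^jp\nu_T$ over $0\le j<T$ and $p\in P_T$. Along a
subsequence, $m_T$ converges to a $P$-invariant measure $m$, which projects to the Haar
measure of $G/\Lambda$. We claim that $D(v)\ge\la\rho,v\ra+\kappa$ for this measure.

Let $\cP$ be a finite partition of $G/\Lambda$ into sets of small diameter with
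piecewise smooth boundaries, pulled back to $Z$. Let $\eta$ be the partition of the
atoms of $\cP$ into local $N_v$-orbits, which we call plaques. Consider the
conditional entropy
\[
h_k(\nu)=\mathsf H_\nu(\cP_k\mid\eta),\qquad\cP_k=a^{-1}\cP\vee\dots\vee a^{-k}\cP.
\]
It is concave in $\nu$. If the diameter is small enough, $\eta\vee\cP_k$ refines
$a^{-k}\eta$, so that $h_{k+l}(\nu)\le h_k(\nu)+h_l(a^k\nu)$. Finally $h_k$ is upper
semicontinuous at $m$. Indeed, on each atom of $\cP$ the plaques are the fibers of a
continuous projection to a transversal, so $\eta$ is an increasing limit of finite
partitions with $m$-null boundaries.

Let us bound $h_T(p\nu_T)$ from below. We may compute on $\Omega\times G/\Lambda$,
where the partition into plaques is finer. Let $E=pE_T\times G/\Lambda$, and let
$\ell(z)$ be the $N_v$-Haar measure of the intersection of $E$ with the plaque of $z$.
Each atom of $\eta\vee\cP_T$ has Haar measure $\lesssim e^{-2\la\rho,v\ra T}$. By
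Jensen's inequality,
\[
h_T(p\nu_T)\ge2\la\rho,v\ra T-\log\Bigl(\frac1{|E|}\int_E\frac{dz}{\ell(z)}\Bigr)-O(1).
\]
The integral is the transverse measure of the set of plaques where $\ell>0$. It is
bounded by a constant times the volume of $G_1E$, which is $e^{o(T)}$. By \eqref{ET},
$h_T(p\nu_T)\ge(\la\rho,v\ra+\kappa)T-o(T)$, uniformly in $p\in P_T$. Subadditivity gives
\[
h_T(\nu)\le\tfrac1k\sum\nolimits_{0\le j<T}h_k(a^j\nu)+2k\log|\cP|.
\]
By concavity and semicontinuity, $h_k(m)\ge k(\la\rho,v\ra+\kappa)$ for all $k$.

By the Borel--Cantelli lemma on $G/\Lambda$, for $m$-almost every $z$ there is a
neighborhood $B_z\subset B$ of $e$ in $N_v$ such that $a^{-j}B_zz$ lies in the plaque of
$a^{-j}z$ for all $j\ge0$. Let $\beta(z)=\log(m_z(B)/m_z(B_z))<\infty$, where $B$ is so
large that $Bz$ contains the plaque of $z$. The information function of $\cP_k$ given
$\eta$ is at most
\[
\log\frac{m_z(B)}{m_z(a^{-k}Ba^k)}+\beta(a^kz),
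\]
and it exceeds $k\log|\cP|+t$ with probability at most $e^{-t}$. Hence
\[
h_k(m)\le kD(v)+\int\min\{\beta,k\log|\cP|\}\,dm+1=kD(v)+o(k),
\]
which proves the claim. The same argument applies to $a^{-1}$ and $a^T\nu_T$, with the
same limit $m$. Thus $\mathcal F(v)\ge2\kappa$. By Lemma~\ref{upper}, almost every
$A$-ergodic component of $m$ has the required properties.
\end{proof}

\begin{lemma}\label{blocks}
There is an ordered partition such that $\mu=\sum_It_I\rho_I$, with $t_I$ as in
Proposition~\ref{step1}, and such that $MU^-$ preserves a probability measure on $Z$.
\end{lemma}

\begin{proof}
Take the measure $m$ of Lemma~\ref{lower}. We have $c_{ij}\ge0$ if $\mu_i=\mu_j$. Expand
the inequality $\mathcal F(v+\varepsilon H)\le2\kappa\|v+\varepsilon H\|$ to first order
in $\varepsilon$. Using both signs of $\varepsilon$, we get
\begin{equation}\label{c}
c_{ij}=0\ \text{ if }\mu_i=\mu_j,\qquad2\mu=\sum\nolimits_{i<j}c_{ij}(e_i-e_j).
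\end{equation}

Let us show that all $c_{ij}$ are nonnegative. If $c_{ij}>0$, then $d_{ij},d_{ji}>0$.
By (EK2), for every third index $l$, we have $d_{il}=d_{jl}\in\{0,1\}$ and
$d_{li}=d_{lj}\in\{0,1\}$, hence $c_{il}=c_{jl}\in\{0,\pm1\}$. In particular ``$i=j$ or
$c_{ij}>0$'' is an equivalence relation. If $i<j$ are consecutive elements of one
class, \eqref{c} gives
\[
0<\mu_i-\mu_j=c_{ij}+\sum\nolimits_{i<l<j}c_{il}.
\]
Here $c_{ij}\le1$ and $c_{il}\in\{0,-1\}$, so $c_{il}=0$ for $i<l<j$. Write
$2\mu=\zeta^+-\zeta^-$, where $\zeta^\pm=\sum_{i<j}\max\{\pm c_{ij},0\}(e_i-e_j)$. We
have just seen that the coordinates of $\zeta^-$ are constant on each class, so
$\zeta^-\perp\zeta^+$. As $\mu$ is dominant,
$0\le\la2\mu,\zeta^-\ra=-\|\zeta^-\|^2$. Hence $\zeta^-=0$, and no $c_{ij}$ is negative.

The relation ``$i=j$ or $d_{ij}>0$'' is therefore total, and it is transitive by
(EK2). It defines an ordered partition. We have $c_{ij}=0$ between different parts,
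and $c_{ij}\in[0,1]$ in a part of size $2$. By (EK2), $c_{ij}=1$ in the larger parts,
which gives the formula for $\mu$. By (EK2) again, $m$ is invariant under $M$ and under
all the $U_{ij}\subset U^-$ which do not commute with $M$. These groups generate a
normal subgroup of $MU^-$ with nilpotent quotient. We conclude by averaging $m$ over
this quotient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
There are finitely many ordered partitions, so one of them satisfies
Lemma~\ref{blocks} for a cofinal family of algebras $\mathcal B$. By weak compactness,
$\mathcal A$ has an $MU^-$-invariant mean $\mathsf m$.

Let $\mathcal N$ be the algebra of $U$-invariant functions in $L^\infty(\Omega)$ on
which $M$ acts continuously in norm. Let $C$ be the centralizer of $M$ in the block
diagonal Levi subgroup. Given densities $\alpha$ on $C$ and $\beta$ on $U^-$, set
\[
F_\beta(x)=\int_C\int_{U^-}F(cux)\,\alpha(c)\,\beta(u)\,du\,dc\qquad(F\in\mathcal N).
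\]
The product map $U\times M\times C\times U^-\to G$ is a submersion. So $F_\beta$ is a
norm limit of averages of $F$ against densities on $G$, and $F_\beta\in\mathcal A$. We
have $\mathsf m(F_{\beta*\beta'})=\mathsf m(F_\beta)$ for every density $\beta'$ on $U^-$.
Letting $\beta'$ run through a F\o lner sequence shows that $\mathsf m(F_\beta)$ does
not depend on $\beta$. For $h\in M$, we have $(F\circ h)_\beta=F_{h\beta h^{-1}}\circ h$.
Hence $F\mapsto\mathsf m(F_\beta)$ is an $M$-invariant mean on $\mathcal N$. By Day's
convexity argument (see \cite[Appendix G]{BHV}), $M$ has almost invariant densities on
$\Omega\erg U$. As $M$ has property~(T), it has an invariant one.
\end{proof}

\section{Second step: invariant measures}

Assume from now on that $M\ne\{e\}$, and let $S=M\ltimes U$. We call
\emph{admissible} the irreducible $M$-modules which occur in the Lie algebra
$\mathfrak u$. Such a module is trivial, or its restriction to some factor
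$\SL(k,\R)$ of $M$ is a multiple of $\R^k$ or of its dual.

For a connected subgroup $U_0$ of $U$ normalized by $M$, let $S_0^\flat$ denote the
normal closure of $M$ in $S_0=MU_0$. It is generated by $M$ and by subgroups which are
contracted by elements of $M$. By Mautner's lemma, an $M$-invariant density on an
$S_0$-space is $S_0^\flat$-invariant. If the space is ergodic, a convex combination of
countably many translates of this density is moreover positive almost everywhere.

\begin{proposition}\label{step2}
Let $W$ be an ergodic nonsingular $S$-space such that $W\erg U$ carries an
$M$-invariant density. Then there are a subgroup $S_0=MU_0$ as above and an equivariant
map $W\to S/S_0$ whose fiber $W_0$ carries a positive $S_0^\flat$-invariant density.
\end{proposition}

We first treat one abelian layer. Recall that a nonsingular action of a vector space
$V$ splits into a conservative and a dissipative part. On the former,
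$\int_V(wf)(x)\,dw\in\{0,\infty\}$ almost everywhere, for every density $f$. On the
latter, these integrals are finite.

\begin{lemma}\label{key}
Let $V$ be admissible, and let $W$ be a nonsingular $M\ltimes V$-space such that
$W\erg V$ carries an $M$-invariant density. If $V$ is the trivial module, or if $V$ acts
conservatively, then $W$ carries an $M$-invariant density.
\end{lemma}

\begin{proof}
Give $V$ an inner product for which the symmetric elements of $\mathfrak m$ act
symmetrically. Let $\xi$ be a standard Gaussian vector in $V$, and let $p_g$ be the
density of $g\xi$, for $g\in\mathrm{GL}(V)$. Choose a density $f$ on $W$ whose image on
$W\erg V$ is $M$-invariant, and set $F_g=p_g*f$. For $h\in M$, the function $hf-f$
annihilates $L^\infty(W)^V$, so it lies in the closed span of the coboundaries
$wf'-f'$. Hence, for the dilates $\theta_t(w)=e^{-t\dim V}\theta(e^{-t}w)$ of any
$\theta\in L^1(V)$,
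\begin{equation}\label{forget}
\|\theta_t*(hf-f)\|_1\longrightarrow0\qquad(t\to+\infty).
\end{equation}
In particular $\|hF_{e^t}-F_{e^th}\|_1\to0$, locally uniformly in $h$. If $V$ is
trivial, the $F_{e^t}$ are thus almost invariant, and we are done. Assume now that $V$
is nontrivial.

\smallskip\noindent
(a) \emph{A differential identity.}
Let $x$ have density $f$ and be independent of $\xi$. Then $y=(g\xi)x$ has density
$F_g$. Let $q=q_y$ be the conditional law of $\xi$ given $y$. We have
\[
\frac{((gw)F_g)(y)}{F_g(y)}=\int_Ve^{\la w,\xi\ra-|w|^2/2}\,dq(\xi)=:e^{\ell(w)}.
\]
Set $Q=-\Hess\ell(0)=\mathrm{Id}-\Cov(q)$ and $J(g)=\E\,Q$. The average of $q$ is the
standard Gaussian law, so all moments of $Q$ are bounded uniformly in $g$. We claim
that, for every symmetric operator $B$ on $V$,
\begin{equation}\label{bruijn}
\tfrac d{ds}\big|_{s=0}J(ge^{sB})=BJ(g)+J(g)B-2\,\E[QBQ].
\end{equation}
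This is the classical formula for the derivative of the Fisher information along the
heat flow (compare \cite{Vil}). To check it, take $g=\mathrm{Id}$ and let $\partial_i$
denote the derivatives along $V$-orbits. At $s=0$, the function $F=F_{e^{sB}}$
satisfies $\partial_sF=\mathcal DF$, where $\mathcal D=\sum B_{kl}\partial_k\partial_l$.
The Leibniz rule gives
\[
(\partial_s-\mathcal D)\bigl(\partial_iF\,\partial_jF/F\bigr)=-2F\,(QBQ)_{ij}.
\]
Derivatives along $V$ have integral zero on $W$, and the matrix
$\int_W\partial_iF\,\partial_jF/F$ equals $e^{-sB}J(e^{sB})e^{-sB}$. This proves
\eqref{bruijn}.

\smallskip\noindent
(b) \emph{The limit laws.}
Let $h\in M$. The law of $Q$ is the same for the data $(f,e^t)$ and $(hf,e^th)$. By
\eqref{forget}, applied to $p_h$ and to its derivatives of order at most $2$, it is
asymptotically the same for $(f,e^th)$ as well. Now let $B\in\mathfrak m$ be symmetric.
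At $g=e^{t+sB}$, formula \eqref{bruijn} gives
\[
\partial_tJ=2\,\E[Q-Q^2],\qquad
\partial_s\tr(BJ)-\partial_t\tr(B^2J)=\E\,\|[B,Q]\|^2.
\]
Integrate the first identity over $0\le t\le T$, and the second one over $0\le s\le1$
and $0\le t\le T$. Since $J$ is bounded and $J(e^{t+B})-J(e^t)\to0$, we obtain, at
$g=e^t$,
\begin{equation}\label{cesaro}
\frac1T\int_0^T\E[Q-Q^2]\,dt\to0,\qquad\frac1T\int_0^T\E\,\|[B,Q]\|^2\,dt\to0.
\end{equation}

Choose $t$ uniformly in $[0,T]$. Along a subsequence $T\to\infty$, the random measure
$q$ converges in law. The functions $\ell$ and their derivatives converge with it, since
the average of $q$ remains Gaussian. Before the limit, the quantity
$\E\bigl[\|[B,\Hess\ell(w)]\|^2e^{\ell(w)}\bigr]$ does not depend on $w$, because it is
the integral of a translate of $\|[B,Q]\|^2F_g$. By \eqref{cesaro} and Fatou's lemma,
the limit $\Hess\ell(w)$ commutes with $M$ for all $w$. It is therefore scalar, and
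hence constant, as $\dim V\ge2$. So the limit $q$ is Gaussian, with covariance
$c\,\mathrm{Id}$ for some random $c\ge0$. Almost surely
\[
\int_V e^{|\xi|^2/2}(1+|\xi|)^{-\dim V-1}\,dq(\xi)<\infty.
\]
Thus $c\le1$, and $q$ is centered if $c=1$. Finally \eqref{cesaro} gives $\E[c(1-c)]=0$.
So $q$ is almost surely the standard Gaussian law or a Dirac mass.

\smallskip\noindent
(c) \emph{The Gaussian case.}
Assume that $c=1$ with probability $\varepsilon>0$. Let $\pi$ be the unitary
representation of $M$ on $L^2(W)$. For $h\in M$,
\[
\bigl\la\pi(h)\sqrt{F_{e^t}},\sqrt{F_{e^t}}\bigr\ra
=\int_W\sqrt{F_{e^th}F_{e^t}}+o(1)
=\E\Bigl(\int_V\frac{p_h}{p_{\mathrm{Id}}}\,dq\Bigr)^{1/2}+o(1).
\]
The inner integral is lower semicontinuous in $q$, and it equals $1$ at the standard
Gaussian law. So the averages over $[0,T]$ have lower limit at least $\varepsilon$ along
our subsequence, for every $h$. By Fatou's lemma, $\|\pi(\beta)\|\ge\varepsilon$ for
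every probability measure $\beta$ on $M$. By property~(T), $\pi$ has a nonzero invariant
vector, and we are done.

\smallskip\noindent
(d) \emph{The Dirac case.}
It remains to show that $c$ cannot vanish almost surely. Otherwise, there is a sequence
$t\to+\infty$ along which $\E\tr\Cov(q)\to0$ at $g=e^t$, hence also at $g=e^th$ for each
$h\in M$. Let $\xi'$ be a copy of $\xi$, conditionally independent given $y$, and let
$w=g(\xi'-\xi)$. Denote by $\lambda_t(f,h)$ the law of the line $\R w\in\mathbb P(V)$, for
$g=e^th$. By equivariance,
\[
\lambda_t(hf,h)=h_*\lambda_t(f,e).
\]

Given $(x,\xi)$, the density of $w$ is proportional to $p_g(g\xi+w)\,(wf)(x)$. Fix $h$.
Since $\E|w|^2=o(e^{2t})$, there are radii $R_t\to\infty$, with $R_t=o(e^t)$, such that
$|w|\le R_t$ with probability $1-o(1)$, both for $g=e^t$ and for $g=e^th$. On this ball,
$p_g(g\xi+w)/p_g(g\xi)\to1$ uniformly for bounded $\xi$. So, up to $o(1)$ in total
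variation, the conditional density of $w$ given $x$ is proportional to
$\mathbf 1_{|w|\le R_t}(wf)(x)$ in both cases. Hence
$\lambda_t(f,h)-\lambda_t(f,e)\to0$. Moreover, by conservativity, $|w|\to\infty$ in
probability.

Next, let $p$ be a fixed Gaussian density and let $u$ be an independent vector of law
$p$. The pair $(g\xi+u,u)$ is $o(1)$-close in total variation to $(g\xi,u)$. Up to this
error, replacing $f$ by $p*f$ adds to $w$ the difference of two independent copies of
$u$. As $|w|\to\infty$, we get $\lambda_t(p*f,h)-\lambda_t(f,h)\to0$ weakly. The same
holds for $hf$. Finally, the law of $w$ depends on $f\in L^1(W)$ in a Lipschitz way for
the total variation norm, with an absolute constant, and $\|p*(hf-f)\|_1$ can be made
arbitrarily small by \eqref{forget}. Therefore $\lambda_t(hf,h)-\lambda_t(f,h)\to0$
weakly.

So every weak limit of $\lambda_t(f,e)$ is an $M$-invariant probability measure on
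$\mathbb P(V)$. A probability measure on a projective space which is invariant under a
unipotent one-parameter group is carried by its fixed points. Hence $M$ fixes a line of
$V$, a contradiction.
\end{proof}

For integrable cocycles, the next lemma belongs to the cocycle superrigidity theory of
Zimmer and Fisher--Margulis \cite{FM}. No integrability is available here, so we give a
direct proof.

\begin{lemma}\label{linear}
Let $V$ be admissible and nontrivial. Let $W$ be a nonsingular $M\ltimes V$-space on
which $V$ acts dissipatively, and assume that $W\erg V$ carries a positive $M$-invariant
density. Then there is a unique $M\ltimes V$-equivariant map $\Phi:W\to V$.
\end{lemma}

\begin{proof}
Let $M_1=\SL(k,\R)$ be a factor of $M$ acting nontrivially on $V$. Its only invariant
probability measure on $V$ is the Dirac mass at $0$. The difference of two
$M_1\ltimes V$-equivariant maps is an equivariant map on $W\erg V$, so it vanishes. By
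this uniqueness, an $M_1\ltimes V$-equivariant map is equivariant under the other
factors as well. We are thus reduced to $M=M_1$.

The coordinatewise median of the finite measure $(wf)(x)\,dw$, for a positive density
$f$, defines a $V$-equivariant map $\Phi_0:W\to V$. We must show that the cocycle
$b(h,z)=\Phi_0(hx)-h\Phi_0(x)$, where $z$ is the image of $x$ in $W\erg V$, is a
coboundary. We may assume for this that it takes values in $\R^k$.

Let $P_i$ be the parabolic subgroup of matrices $h$ whose $i$-th row is
$h_{ii}e_i^*$, and let $N_i$ be its unipotent radical. The coordinate $b_i$ is an
additive cocycle on $\SL(k-1,\R)\ltimes N_i$. Twist the representation of this group on
$L^2(W\erg V)$ by $e^{\sqrt{-1}\,\varepsilon b_i}$. The constant function is almost
invariant as $\varepsilon\to0$. Since $k\ge3$, relative property~(T) makes it almost
invariant uniformly on $N_i$ \cite{BHV,Jol}. So $b_i|_{N_i}$ is bounded in probability,
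and it is a coboundary by \cite{MS}. After correcting $\Phi_0$, we may assume that
$b_i=0$ on $N_i$, for all $i$.

For $h\in P_i$, the function $b_i(h,\cdot)$ is then $N_i$-invariant, hence $M$-invariant
by Moore's theorem. So $b_i(hh')=b_i(h)+h_{ii}b_i(h')$ on $P_i/N_i$. Taking for $h'$ a
central element with $h'_{ii}\ne1$ shows that $b_i(h)$ is a fixed multiple of $h_{ii}-1$.
After a second correction, $b_i=0$ on $P_i$, for all $i$.

Now $b=0$ on diagonal matrices, and $b(u,z)=\beta(z)e_j$ for $u\in U_{jl}$, where
$\beta$ is a real function. A diagonal matrix $a$ with $a_{jj}=a_{ll}=2$ commutes with
$u$, so $\beta(az)=2\beta(z)$. As $a$ preserves a probability measure, $\beta=0$. Hence
$b=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step2}]
Choose $S_0=MU_0$ of minimal dimension such that there is an equivariant map
$W\to S/S_0$. Then $W$ is induced from the ergodic $S_0$-space $W_0$, and
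$W_0\erg U_0=W\erg U$. We may therefore replace $(S,U,W)$ by $(S_0,U_0,W_0)$, and we have
to find an $M$-invariant density on $W$.

Take an $M$-invariant central series $U=U_1\supset U_2\supset\cdots$ with irreducible
quotients. We show by induction that each $W\erg U_i$ carries an $M$-invariant density.
Assume this for $i$. We can take the density positive and $S^\flat$-invariant. Set
$\bar U=U/U_{i+1}$, $V=U_i/U_{i+1}$ and $W'=W\erg U_{i+1}$. By ergodicity, $V$ acts on
$W'$ either conservatively or dissipatively. By Lemma~\ref{key}, it suffices to exclude
the case where $V$ is nontrivial and dissipative.

In that case, let $\Phi:W'\to V$ be given by Lemma~\ref{linear}. For $u\in\bar U$, set
$b(u,x)=\Phi(ux)-\Phi(x)$. As $V$ is central, this is a function on $W\erg U_i$. It
satisfies
\begin{equation}\label{b}
b(huh^{-1},hx)=h\,b(u,x)\qquad\forall\,h\in M.
\end{equation}
By uniqueness of $\Phi$, it vanishes for $u$ in the centralizer $\bar U^M$.

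Let $\bar U^\flat\supset V$ be the normal subgroup generated by the exponentials of the
weight vectors of the nontrivial irreducible submodules of $\bar{\mathfrak u}$. Then
$\bar U=\bar U^\flat\bar U^M$. Each of these generators $u$ commutes with a unipotent
$h\in M$ which is nontrivial in every factor. By \eqref{b} and Poincar\'e recurrence,
$b(u,x)$ is fixed by $h$, so $b(u,\cdot)$ is $h$-invariant. By the theorems of Moore and
Mautner, it is $S^\flat$-invariant. By the cocycle identity, this holds for all
$u\in\bar U^\flat$, and $\beta_x=b(\cdot,x)$ is a homomorphism $\bar U^\flat\to V$. It is
$M$-equivariant, and it is the identity on $V$.

The map $x\mapsto(\Phi(x),\beta_x)$ is thus equivariant for an algebraic action of $S$ on
$V\times\operatorname{Hom}_M(\bar U^\flat,V)$. Here $h\in M$, $u\in\bar U^\flat$ and
$c\in\bar U^M$ send $(w,\beta)$ to $(hw,\beta)$, $(w+\beta(u),\beta)$ and
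$(w,\beta\circ\Ad c^{-1})$ respectively. By ergodicity, the map takes its values in a
single orbit. This orbit contains a point $(0,\beta)$, whose stabilizer contains $M$ but
not $V$. This contradicts minimality.
\end{proof}

\section{Third step: the normal subgroup}

Let $\cL$ be the set of closed connected subgroups $L$ of $G$ such that $\Gamma\cap L$ is
a lattice in $L$, and such that the unipotent one-parameter subgroups of $L$ generate a
group acting ergodically on $L/(\Gamma\cap L)$. This set is countable \cite{R1}. Let $T$
be a subgroup of $G$ generated by unipotent one-parameter subgroups. We use the following
theorems of Ratner \cite{R1,R2}.
\begin{enumerate}
\item[(R1)] Every ergodic $T$-invariant probability measure on $\Omega$ is carried by an
orbit $gL\Gamma$, with $L\in\cL$ and $T\subset gLg^{-1}$.
\item[(R2)] If $T$ lies in a member of $\cL$, then $\overline{T\Gamma}=L\Gamma$ for some
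$L\in\cL$ containing $T$, and $T$ acts ergodically on this orbit. Thus $L$ is the
smallest member of $\cL$ containing $T$.
\end{enumerate}

Let $\Omega_*\subset\Omega$ be the $S$-invariant set, of positive measure, over which the
density of Proposition~\ref{step1} is positive. Proposition~\ref{step2} applies to almost
every $S$-ergodic component of $\Omega_*$. If $x$ lies over $sS_0\in S/S_0$, set
$T_x=sS_0^\flat s^{-1}$. This group is generated by $U$-conjugates of $M$, and
$T_{sx}=sT_xs^{-1}$ for $s\in S$. By (R1), for almost every $x=g\Gamma$, the group
$g^{-1}T_xg$ lies in a member of $\cL$. By measurable selection over the components, we
obtain a Borel family $(T_x)$ with these three properties on an invariant conull subset
of $\Omega_*$, which we still denote by $\Omega_*$.

Let $G_*$ be the preimage of $\Omega_*$ in $G$. For $g\in G_*$, let $L_g$ be the smallest
member of $\cL$ containing $g^{-1}T_{g\Gamma}g$. Then
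$L_{g\gamma}=\gamma^{-1}L_g\gamma$ for all $\gamma\in\Gamma$.

\begin{lemma}\label{constant}
The map $g\mapsto L_g$ is almost everywhere equal to a constant $L$. Moreover, for almost
every $g\in G$, the group $gLg^{-1}$ contains a $U$-conjugate of $M$.
\end{lemma}

\begin{proof}
Let $L$ and $L'$ be values taken on sets $E$ and $E'$ of positive measure. The inclusion
$\mathfrak m\subset\mathfrak u+\Ad(g)\mathfrak l'$ holds on $E'$. It is an equality between
two ranks which are constant on a nonempty Zariski open set, so it holds for almost every
$g\in G$. For such $g$, let $T'(g)$ be the connected group whose Lie algebra is the last
term of the derived series of $\mathfrak s\cap\Ad(g)\mathfrak l'$. By the Levi--Malcev
theorem, $gL'g^{-1}$ contains $U$-conjugates of $M$, and $T'(g)$ is the group they
generate. Its Lie algebra is a rational function of $g$.

We claim that $T'(g)\subset T_{g\Gamma}$ for almost every $g\in G_*$. The group $T'(g)$
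preserves the finite homogeneous measure on $gL'\Gamma$. Restrict this measure to
$\Omega_*$ and push it to the Grassmannian of $\mathfrak s$ by $x\mapsto\mathfrak t_x$. As
$T'(g)$ is generated by unipotent one-parameter subgroups, the image is carried by fixed
points. So $T'(g)=T'(gl)$ normalizes $T_{gl\Gamma}$, for almost every $l\in L'$ with
$gl\in G_*$. The quotient of the normalizer $N_S(T_x)$ by $T_x$ is nilpotent, and $T'(g)$
is perfect. Hence $T'(gl)\subset T_{gl\Gamma}$, and the claim follows from Fubini's
theorem.

In particular $T'(g)\subset gLg^{-1}$ almost everywhere on $E$. By rationality, this holds
almost everywhere on $G$. For almost every $g\in E'$, we get
$T_{g\Gamma}\subset T'(g)\subset gLg^{-1}$. Hence $L'\subset L$, and $L=L'$ by symmetry.
\end{proof}

The last lemma rests on a volume estimate of the type used by Benoist and Kobayashi
\cite{BK}. Let $\rho_M=\sum_{|I|\ge3}\rho_I$.

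\begin{lemma}\label{size}
We have $\kappa(\Gamma\cap L)\ge\|\rho_M\|$.
\end{lemma}

\begin{proof}
Consider the real algebraic set $\Sigma=\{g\in G\mid\mathfrak m\subset\Ad(g)\mathfrak l\}$.
By Lemma~\ref{constant}, $U\Sigma$ has full measure in $G$. By Sard's theorem and
$U$-equivariance, the product map from $U$ times a smooth stratum of $\Sigma$ is a
submersion at some point $(e,g)$. Let $L_0=gLg^{-1}$. Tangent vectors to $\Sigma$ at $g$,
translated on the right to $\mathfrak g$, are $M$-fixed modulo $\mathfrak l_0$. So an
$M$-invariant complement $\mathfrak q$ of $\mathfrak l_0$ is isomorphic to the sum of a
submodule of $\mathfrak u$ and of a trivial module. The sum of the positive eigenvalues of
$\rho_M$ on $\mathfrak q$ is therefore at most the corresponding sum on $\mathfrak u$, namely
\[
\tfrac12\sum\nolimits_{U_{ij}\subset U}|\la e_i-e_j,\rho_M\ra|
=\la\rho,\rho_M^+\ra-\|\rho_M\|^2.
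\]

Let $a_t=\exp(t\rho_M)\in M$. It fixes the point $gL\in G/L$, and it acts linearly in the
exponential chart given by $\mathfrak q$. If $O$ is a compact $K$-invariant neighborhood of
$gL$, we deduce that
\[
|O\cap a_t^{-1}O|\gtrsim e^{t(\|\rho_M\|^2-\la\rho,\rho_M^+\ra)}\qquad\forall\,t\ge0.
\]
The preimage of $O$ in $G/(\Gamma\cap L)$ is $K$-invariant and has finite volume. Apply
\eqref{mean} to the group $\Gamma\cap L$. The Schur test with the function $\varphi$ gives
\[
|O\cap a_t^{-1}O|\lesssim\Xi(a_t)^{1/2}\,\Xi(a_t^{-1})^{1/2}
\le e^{t(\kappa(\Gamma\cap L)\|\rho_M\|-\la\rho,\rho_M^+\ra)+o(t)}.
\]
We conclude by letting $t\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_1,\dots,k_r$ be the sizes of the parts with at least three elements in
Proposition~\ref{step1}. The vectors $\rho_I$ are orthogonal, and
$\|\rho_I\|^2=(|I|^3-|I|)/12$. Hence $\lambda_*=\|\rho\|^2-\|\rho_M\|^2$ and
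\[
\kappa(\Gamma)^2=\|\rho_M\|^2+\tfrac12\sum\nolimits_{|I|=2}t_I^2
\le\|\rho_M\|^2+\tfrac12\bigl\lfloor\tfrac{n-k}2\bigr\rfloor.
\]
By Theorem~\ref{AZ}, this is the first inequality in (iv). The second one holds for any
subgroup of $\Gamma$.

If $r=0$, take $L=\{e\}$, so that $\lambda_0(X)=\lambda_*$. The dominant vector $\mu$ then
satisfies $\mu_{n+1-i}=-\mu_i$ and $|\mu_i|\le\frac12$. So $\la\mu,H\ra\le\la\Theta,H\ra$
on $\overline{\fa^+}$, which gives (iii).

If $r\ge1$, take the group $L$ of Lemma~\ref{constant}. It is normalized by $\Gamma$, since
$L_{g\gamma}=\gamma^{-1}L_g\gamma$. Properties (i) and (ii) follow from (R2), and the last
inequality in (iv) follows from Lemma~\ref{size}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to show that $r\ge1$ contradicts each assumption. If $r\ge1$, then $\Gamma_L$
maps with amenable kernel onto a lattice in a semisimple group of rank at least $2$
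(Remark~\ref{arith}). This lattice contains $\Z^2$ \cite{PR}. The preimage of $\Z^2$ is a
discrete amenable linear group, hence is virtually polycyclic. Its Hirsch length is at
least $2$, so it contains $\Z^2$, which contradicts (a). The Haagerup property passes from a
lattice to the ambient group and to closed subgroups, and $L$ contains a copy of
$\SL(3,\R)$. This contradicts (b). If $\Gamma$ is Zariski dense, then $\mathfrak l$ is a
nonzero ideal of $\mathfrak g$, so $L=G$ and $\Gamma$ is a lattice. This contradicts (c).
\end{proof}

\end{document}
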